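# Nielsen realisation, cocompact classifying spaces, and the dimension of $\mathrm{Out}(A_\Gamma)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be any right-angled Artin group. We show that every finite extension of $A$ is a CAT(0) group, which settles the Nielsen realisation problem for $A$. We deduce that the full group $\mathrm{Out}(A)$ has a cocompact classifying space for proper actions. We also give a closed formula for its virtual cohomological dimension, and show that this dimension is attained by a polycyclic subgroup.

## 1. Introduction

Let $A=A_\Gamma$ be the right-angled Artin group (RAAG) of a finite simplicial graph $\Gamma$ with vertex set $V$. Let $\Sigma\mathrm{Out}(A)\le U(A)\le\mathrm{Out}(A)$ be the symmetric and untwisted subgroups.

### Previous results

*Cocompact actions.* Charney–Stambaugh–Vogtmann [CSV] built a contractible complex with a proper cocompact action of $U(A)$. Corrigan [Co] did so for $\Sigma\mathrm{Out}(A)$, and Abgrall [Ab] treated relative untwisted groups. The full group $\mathrm{Out}(A)$ acts with finite stabilisers, but not in general cocompactly, on the contractible Outer space of Bregman–Charney–Vogtmann [BCV1]. Day–Wade [DW] showed that it has a finite-index subgroup with a finite classifying space.

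*Finite subgroups.* Hensel–Kielak [HK1] asked whether every finite group of outer automorphisms of $A$ is realised by isometries of a compact non-positively curved space. They proved this for subgroups of a finite-index subgroup $U^0(A)$ of $U(A)$; see also Fioravanti [Fi] for the untwisted case. In [BCV2] it is shown that $U^0(A)$ has finitely many conjugacy classes of finite subgroups, and the extension to $\mathrm{Out}(A)$ is left open.

*Dimension.* Day–Sale–Wade [DSW] gave an algorithm computing the virtual cohomological dimension (vcd) of $\mathrm{Out}(A)$. They asked for a closed formula, and conjectured that the vcd is the Hirsch length of a polycyclic subgroup. Millard–Vogtmann [MV] bounded $\operatorname{vcd}U(A)$ below by the *principal rank*, which they showed is the largest rank of a free abelian subgroup generated by $\Gamma$-Whitehead automorphisms. Corrigan [Co] proved the analogous equality for $\Sigma\mathrm{Out}(A)$, and noted that no failure of equality is known for $U(A)$.

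### New results

**Theorem A.** Every group containing $A$ as a normal subgroup of finite index acts properly and cocompactly by isometries on a proper CAT(0) space.

Consequently, for $F$ finite, a homomorphism $F\to\mathrm{Out}(A)$ is realised by isometries of a compact locally CAT(0) space with fundamental group $A$ if and only if it is induced by an extension $1\to A\to\hat A\to F\to1$.

Such an extension always exists when $A$ has trivial centre. It can fail to exist for $F_5\times\mathbb Z$ (Example 2.6).

A *cocompact model for $\underline EG$* is a $G$-CW complex with finitely many orbits of cells and finite stabilisers, in which every finite subgroup has contractible fixed set.

**Theorem B.** Each of $\mathrm{Out}(A)$, $\mathrm{Aut}(A)$, $U(A)$ and $\Sigma\mathrm{Out}(A)$ has a cocompact model for $\underline EG$. In particular, each acts properly and cocompactly on a contractible complex and has finitely many conjugacy classes of finite subgroups.

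We identify subsets $S\subseteq V$ with induced subgraphs. Let $\operatorname{lk}S$ be the set of vertices adjacent to all of $S$, with $\operatorname{lk}\emptyset=V$. Let $\partial S$ be the set of vertices outside $S$ adjacent to some vertex of $S$, and let $\omega(S)$ be the largest size of a clique in $S$.

A component $C$ of $\Gamma-L$ is *full* if $\partial C=L$. Call $L$ a *separator* if $\operatorname{lk}L\neq\emptyset$ and $\Gamma-L$ has at least two full components. These full components are the *pieces* of $L$. Let $r_L$ count the one-vertex pieces and $s_L$ the others.

**Theorem C.** Let $\mu$ be the number of inclusion-maximal sets among the links of non-central vertices. Let $\nu$ be the number of non-central vertices, and $\tau$ the number of edges whose endpoints have nested (possibly equal) stars. Summing over separators $L$ and their pieces $C$,

$$\operatorname{vcd}U(A)=\sum_L\Big[(s_L+2r_L-2)\,\omega(\operatorname{lk}L)+\sum_{|C|\ge2}\omega(C\cap\operatorname{lk}L)\Big]-\mu,$$

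$$\operatorname{vcd}\mathrm{Out}(A)=\operatorname{vcd}U(A)+\tau,$$

$$\operatorname{vcd}\Sigma\mathrm{Out}(A)=\sum_L\Big[(s_L+r_L-2)\,\omega(\operatorname{lk}L)+\sum_{C}\omega(C\cap\operatorname{lk}L)\Big]-\nu.$$

The vcd of $\mathrm{Out}(A)$ is the Hirsch length of a polycyclic subgroup, and the vcd of $U(A)$ equals the principal rank.

For $\mathrm{Out}(A)$ the formula returns the known values $2n-3$ for $F_n$, $\binom n2$ for $\mathbb Z^n$, and $4d-1$ for a string of $d\geq2$ diamonds [DW].

Theorems B and C rest on a new normal series, indexed by separators (Theorem 3.5). Unlike the subnormal series of [DW], it is explicit and normal in the whole group. We do not claim that the particular spaces of [CSV, BCV1] are models for $\underline EG$, or that our models have minimal dimension.

### Conventions

Write $\bar S=S\cup\partial S$ and $S^\perp=\bigcap_{s\in S}\operatorname{st}s$. The subgroup $A_S=\langle S\rangle$ is a retract of $A$. Its centraliser is $A_{S^\perp}$ and its normaliser is $A_S\times A_{\operatorname{lk}S}$. The intersection of $A_S$ with a conjugate of $A_{S'}$ has the form $pA_Tp^{-1}$, with $p\in A_S$ and $T\subseteq S$ [AM, §3].

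Write $v\le w$ if $\operatorname{lk}v\subseteq\operatorname{st}w$, and $v\sqsubseteq w$ if $\operatorname{st}v\subseteq\operatorname{st}w$. Both are preorders. Let ${\uparrow}S$ be the upward closure of $S$ under $\sqsubseteq$, and let $[u]$ be the set of vertices with the same star as $u$. If $K$ is a clique, so is ${\uparrow}K$.

By Laurence–Servatius [La], $\mathrm{Aut}(A)$ is generated by graph symmetries and the following *elementary automorphisms*:

- inversions of generators;
- partial conjugations of a component of $\Gamma-\operatorname{st}w$ by $w$;
- transvections $v\mapsto vw$ or $v\mapsto wv$, for distinct $v\le w$.

A transvection is a *twist* if $v,w$ are adjacent, so that $v\sqsubseteq w$. Otherwise it is a *fold*, and $\operatorname{lk}v\subseteq\operatorname{lk}w$. Omitting twists gives generators for $U(A)$. Omitting all transvections gives generators for $\Sigma\mathrm{Out}(A)$ [Co, §3].

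Twists and inversions preserve each abelian group $A_{{\uparrow}v}$. Hence the group they generate acts faithfully on $H_1(A)$.

Call $u$ *dominant* if $v\sqsubseteq u$ for some $v\ne u$. If also $u\le w$, then $v\in\operatorname{st}w$, so $w\in\operatorname{st}u$. Thus:

**(D)** If $u$ is dominant and $u\le w$, then $u\sqsubseteq w$. In particular, dominant vertices cannot be folded.

## 2. Proof of Theorem A

Let $A$ be normal of finite index in $\hat A$. We first cubulate $A$ in a way adapted to $\hat A$. We then use all $\hat A$-translates of the walls to build a larger cube complex, and cut out a cocompact convex subset. The last step is inspired by the truncation of cubulations in [HW].

### 2.1 Invariant linear data

Put $I(v)=\operatorname{st}v$ if $v$ is dominant, and $I(v)=\operatorname{lk}v$ otherwise. This set is closed upwards under $\le$. Indeed, if $y\in\operatorname{lk}v$ and $y\le w$, then $w\in\operatorname{st}v$, and $w=v$ forces $v$ to be dominant. The case $y=v$ is (D). Also, $\operatorname{st}v-\operatorname{st}w$ is connected when $w\notin\operatorname{st}v$. It follows that every elementary automorphism preserves the conjugacy class of $A_{I(v)}$.

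Let $\mathcal S$ be the set of conjugates of the groups $A_{I(v)}$, and let $\mathcal P\subseteq\mathcal S$ consist of those with $v$ dominant. Both sets are invariant under $\mathrm{Aut}(A)$. Each $P\in\mathcal P$ is its own normaliser in $A$, and $Z(A_{\operatorname{st}u})=A_{{\uparrow}u}$. Define a normal subgroup of $P$ by
$$R(P)=\langle P\cap Q: Q\in\mathcal S,\ Z(P)\not\le Q\rangle .$$

**Lemma 2.1.** If $u$ is dominant and $P=A_{\operatorname{st}u}$, then $H_1(P/R(P);\mathbb Q)$ has basis $\{v:v\sqsubseteq u\}$.

*Proof.* If $v\in\operatorname{st}u$ and $v\not\sqsubseteq u$, then $v$ has a neighbour $x\notin\operatorname{st}u$. The group $A_{I(x)}$ contains $v$ but not $u$, so $v\in R(P)$.

Conversely, let $Q=aA_Ia^{-1}\in\mathcal S$, and write $P\cap Q=pA_Tp^{-1}$ with $p\in P$. Suppose $T$ contains some $v\sqsubseteq u$. Put $g=a^{-1}p$, and let $s$ be its retraction to $A_I$. Since $gvg^{-1}\in A_I$, we have $v\in I$ and $gvg^{-1}=svs^{-1}$, so $s^{-1}g\in A_{\operatorname{st}v}$. Every $w\sqsupseteq u$ lies in $I$ and commutes with $p$ and with $A_{\operatorname{st}v}$. Hence $a^{-1}wa=gwg^{-1}=sws^{-1}\in A_I$, and $Z(P)\le Q$. Therefore elements of $R(P)$ have exponent sum zero in every $v\sqsubseteq u$. ∎

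Let $W_P\subseteq H_1(P/R(P);\mathbb Q)$ be the span of the image of $Z(P)$. For $P=A_{\operatorname{st}u}$ it has basis $[u]$. By Maschke's theorem there is a projection onto $W_P$ commuting with the finite group $N_{\hat A}(P)/P$. Choose one for each $\hat A$-orbit in $\mathcal P$ and transport it. This gives an $\hat A$-equivariant family of homomorphisms
$$\pi_P:P\to W_P,\qquad R(P)\le\ker\pi_P .$$

For dominant $u$, define a homomorphism $\lambda_u:A\to\mathbb Q$ to be the $u$-coordinate of $\pi_{A_{\operatorname{st}u}}$ on $\operatorname{st}u$, and zero on the other generators. Then
$$\lambda_u(u)=1,\qquad \lambda_u(v)=0\ \text{ unless } v=u\text{ or }\operatorname{st}v\subsetneq\operatorname{st}u.\tag{1}$$
If $P$ is conjugate in $A$ to $A_{\operatorname{st}u}$, then $\ker\pi_P=P\cap\bigcap_{u'\in[u]}\ker\lambda_{u'}$.

### 2.2 An adapted cubulation

**Lemma 2.2.** The group $A$ acts freely, cocompactly and without inverting hyperplanes on a CAT(0) cube complex $X$ with the following properties.

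1. Each $Q\in\mathcal S$ acts cocompactly on a convex subcomplex.
2. The hyperplanes are partitioned $A$-equivariantly into *plain* ones, whose stabilisers lie in $\mathcal S$, and *$P$-hyperplanes* for $P\in\mathcal P$.
3. Let $P$ be conjugate to $A_{\operatorname{st}u}$. The carriers of the $P$-hyperplanes lie in a $P$-cocompact subcomplex. These hyperplanes form one nested sequence $(h_j)_{j\in\mathbb Z}$ for each $u'\in[u]$, and $p\in P$ shifts this sequence by a fixed positive multiple of $\lambda_{u'}(p)$.

*Proof.* Working upwards, choose positive integers $n_v$, equal to $1$ for non-dominant $v$, such that $n_u\lambda_u(v)/n_v\in\mathbb Z$ whenever $\operatorname{st}v\subsetneq\operatorname{st}u$. Define
$$\delta(v)=v^{n_v},\qquad t(v)=v\prod_{u:\ \operatorname{st}v\subsetneq\operatorname{st}u}u^{\,n_u\lambda_u(v)/n_v},\qquad \iota=t\delta .$$
The automorphism $t$ is a product of twists, and $t^{-1}$ has the same triangular form. For dominant $u$, the exponent sum of $u$ in $\iota(a)$ is $n_u\lambda_u(a)$.

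Let $\tilde{\mathbb S}$ be the universal cover of the Salvetti complex $\mathbb S$, with vertex set $A$. Subdivide $\mathbb S$ by cutting each circle $v$ into $n_v$ unit edges. A vertex of the subdivision is an element of $\prod\mathbb Z/n_v$ whose support $\sigma$ is a clique of dominant vertices. Its link is the full subcomplex of the link in $\mathbb S$ on the letters $v^{\pm1}$ with $v\in\sigma^\perp$. So the wrapping map to $\mathbb S$ is a local isometry inducing $\delta$.

Thus $\delta$ is injective, and $\delta(A)$ acts cocompactly on a convex subcomplex $X_0\subseteq\tilde{\mathbb S}$. Each vertex $y$ of $X_0$ lies in $\delta(A)A_\sigma$, for its associated clique $\sigma$. Moreover:

- $yv^{\pm1}\in X_0$ exactly when $v\in\sigma^\perp$;
- $yA_K\subseteq X_0$ for every clique $K\subseteq\sigma^\perp$.

Let $X$ be the subcomplex spanned by the image under $t$ of the vertices of $X_0$. If $K\subseteq\sigma^\perp$ is a clique, then ${\uparrow}K\subseteq\sigma^\perp$ and $t$ preserves $A_{{\uparrow}K}$. Hence $t(y)A_{{\uparrow}K}\subseteq X$, and in particular $X$ is connected. Conversely, suppose $t(y)v^{\pm1}\in X$. Then $y\,t^{-1}(v)^{\pm1}\in X_0$. The vertex $yv^{\pm1}$ lies on a geodesic from $y$ to this vertex, so $v\in\sigma^\perp$. Therefore the links of $X$ are full, and $X$ is convex. Let $A$ act on $X$ through $\iota$.

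Suppose $S={\uparrow}S$. Then $t(A_S)=A_S$, and $\delta$ commutes with the retraction to $A_S$. So $\iota^{-1}(A_S)=A_S$, and the vertices of $X$ in $A_S$ form finitely many $\iota(A_S)$-orbits. This gives cocompactness and property 1.

If a $v$-edge of $X$ starts at $t(y)$, then ${\uparrow}\sigma\subseteq I(v)$. So $t(y)\in\iota(a)A_{I(v)}$ for a unique coset $aA_{I(v)}$. If $v$ is not dominant, the dual hyperplane has stabiliser $aA_{\operatorname{lk}v}a^{-1}$, and we call it plain. If $v$ is dominant, assign it to $P=aA_{\operatorname{st}v}a^{-1}$. The $v$-hyperplanes assigned to $P$ are those crossing the line $\iota(a)\langle v\rangle$, and $p\in P$ shifts them by $n_v\lambda_v(p)$. ∎

### 2.3 An $\hat A$-invariant cubulation

Choose a connected graph $\Omega$ with a free cocompact $\hat A$-action, and with enough vertex orbits that there is an $A$-equivariant surjection $f:\Omega^{(0)}\to X^{(0)}$. This map is a quasi-isometry.

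A *wall* is a pair $[e,h]$, with $e\in\hat A$ and $h$ a hyperplane of $X$, modulo $[ea,h]=[e,ah]$ for $a\in A$. Its *sides* are the sets $ef^{-1}(h^\pm)$. Order the sides by strict inclusion. Two distinct walls are *transverse* if no side of one is strictly contained in a side of the other.

Sageev's construction (see [CS, §2]) gives a CAT(0) cube complex $Y$ with an $\hat A$-action. Its vertices are the upward-closed choices of one side of every wall that differ in finitely many places from the choice made by a vertex of $\Omega$. The walls form finitely many copies of the hyperplane system of $X$, so $Y$ is finite-dimensional. Keeping only the walls $[1,h]$ gives an $A$-equivariant map $q:Y\to X$.

Call $[e,h]$ *plain* if $h$ is plain, and a *$P$-wall* if $h$ is an $e^{-1}Pe$-hyperplane. By equivariance of $\pi_P$, the $P$-walls form finitely many nested sequences, and $p\in P$ shifts each sequence by a nonzero linear function of $\pi_P(p)$. In particular, $\ker\pi_P$ fixes every $P$-wall.

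Let $\partial w$ be the set of endpoints of edges of $\Omega$ cut by the wall $w$. We define a group $Q_w\in\mathcal S$ and a *support* $\Omega_w$.

- If $w$ is plain, $Q_w$ is its stabiliser in $A$, and $\Omega_w$ is the $r$-neighbourhood of $\partial w$.
- If $w$ is a $P$-wall, $Q_w=P$, and $\Omega_w=\Omega_P$ is the $r$-neighbourhood of the union of $\partial w'$ over all $P$-walls $w'$.

By Lemma 2.2, $Q_w$ acts cocompactly on $\Omega_w$. The supports, indexed by plain walls and by $\mathcal P$, form a locally finite family with finitely many $A$-orbits.

Halfspaces of $X$ are connected, so sides of walls are uniformly coarsely connected. We may therefore fix $r$ so large that all supports are connected and:

**(†)** Any side of a wall that misses $\Omega_w$ is strictly contained in a side of $w$.

Let $q_P:Y\to Y_P$ be the 1-Lipschitz quotient that keeps only the $P$-walls. The complex $Y_P$ is a finite-dimensional, locally finite CAT(0) cube complex. Keeping only the $P$-walls $[1,h]$ gives a further map $\kappa_P:Y_P\to\mathbb R^{\dim W_P}$. The lattice $\pi_P(P)$ acts freely on the target by integer translations.

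Hence the virtually abelian group $N_{\hat A}(P)/\ker\pi_P$ acts properly on $Y_P$. It acts cubically, so by semisimple isometries. By the flat torus theorem [BH, II.7.2], it acts cocompactly on a flat $F_P\subseteq Y_P$. Choose these flats $\hat A$-equivariantly, and set
$$d_P(x)=d(q_P(x),F_P)\qquad(x\in Y).$$

### 2.4 Truncation

**Lemma 2.3.** There is $R_0$ such that, for every $P$, we have $d_P\le R_0$

(a) at all vertices coming from $\Omega$, and

(b) on the carrier of every wall $w$ that is neither a $P$-wall nor transverse to all $P$-walls.

*Proof.* (a) A shortest path from a vertex of $\Omega$ to $\Omega_P$ crosses no $P$-wall, and $\Omega_P$ is $P$-cocompact. There are finitely many orbits of $P$, so the bound is uniform.

(b) We first show that $Z(P)\not\le Q_w$. Suppose otherwise, and assume $P=A_{\operatorname{st}u}$. We claim that the elements of $Z(P)$ fixing $w$ have images spanning $W_P$. This is clear if $w$ is plain.

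Let $w$ be a $P'$-wall, with $P'=gA_{\operatorname{st}u'}g^{-1}\neq P$. If $[u']=[u]$, then $g^{-1}ug\in P$. Retracting to $P$ gives $g^{-1}ug=u$, so $g\in P$ and $P'=P$, a contradiction. Thus $[u']\ne[u]$. By (1), the forms $\lambda_v$ with $v\in{\uparrow}u$ are independent on $Z(P)$, and all other $\lambda_v$ vanish there. So the forms indexed by $[u]$ remain independent on $Z(P)\cap\ker\pi_{P'}$. This proves the claim.

Given a $P$-wall $w'$, we can thus choose $z\in Z(P)$ that preserves both sides of $w$ and shifts the sequence containing $w'$. Every $\langle z\rangle$-orbit of vertices in $\Omega$ meets both sides of $w'$. Hence $w$ and $w'$ are transverse, contrary to the hypothesis.

So $Z(P)\not\le Q_w$, and $P\cap Q_w\le R(P)$ fixes every $P$-wall. A $P$-orbit and a $Q_w$-orbit in $\Omega$ meet in at most one $(P\cap Q_w)$-orbit. Hence $\Omega_P\cap\Omega_w$ has a uniformly bounded number of such orbits of vertices. It follows that only a uniformly bounded number of $P$-walls $w'$ have $\partial w'\cap\Omega_w\neq\emptyset$.

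Any other $P$-wall has a side missing the connected set $\Omega_w$. By (†), this side also misses the carrier of $w$. So boundedly many $P$-walls separate a vertex of the carrier from a vertex of $\Omega_w$. Now apply (a). ∎

**Lemma 2.4.** The set $\{d_P\le R_0\}$ is convex in the CAT(0) metric of $Y$.

*Proof.* Suppose $d_P(x)>R_0$. By Lemma 2.3(b), every wall whose carrier contains $x$ is a $P$-wall or is transverse to all $P$-walls. For each wall of neither kind, take the halfspace subcomplex containing $x$. Their intersection $Y'$ is a convex subcomplex and a neighbourhood of $x$.

The walls of $Y'$ form two mutually transverse families, so $Y'$ is a product [CS, Lemma 2.5]. On $Y'$, the map $q_P$ is the projection onto one factor, which is a convex subcomplex of $Y_P$. Thus $d_P$ is convex near $x$.

If a geodesic with endpoints in $\{d_P\le R_0\}$ left this set, then $d_P$ would be convex on a subinterval, equal to $R_0$ at its ends and larger inside. This is impossible. ∎

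**Lemma 2.5.** For each $R$, the map $q$ is finite-to-one on the set of vertices $x$ with $d_P(x)\le R$ for all $P$.

*Proof.* Fix $o\in\Omega^{(0)}$, and consider such vertices $x$ with $q(x)=f(o)$.

In a finite-dimensional CAT(0) cube complex, the cubical hull of a bounded neighbourhood of a convex subcomplex lies in a bounded neighbourhood of that subcomplex. By Lemma 2.2(1), the hull of $f(\Omega_w)$ therefore lies within a uniform distance of $f(\Omega_w)$.

So if $\Omega_w$ is far enough from $o$, some hyperplane $h$ of $X$ separates $f(o)$ from $f(\Omega_w)$. The side of $[1,h]$ containing $o$ is also chosen by $x$. By (†), $x$ and $o$ then choose the same side of $w$.

Hence $x$ can differ from $o$ only on a fixed finite set of plain walls, and on $P$-walls for $P$ in a fixed finite set. For each such $P$, the vertex $q_P(x)$ lies in the $R$-neighbourhood of $F_P$ and has prescribed image under $\kappa_P$. That neighbourhood has finitely many $\pi_P(P)$-orbits of vertices, and $\kappa_P$ is injective on each orbit. This leaves finitely many possibilities for $x$. ∎

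*Proof of Theorem A.* The set $Y_*=\bigcap_P\{d_P\le R_0\}$ is closed and $\hat A$-invariant. It is nonempty by Lemma 2.3 and convex by Lemma 2.4. Vertices of cubes meeting $Y_*$ satisfy $d_P\le R_0+\dim Y$ for all $P$. By Lemma 2.5, these cubes form a locally finite subcomplex on which $A$ acts properly and cocompactly. So $Y_*$ is the required space.

Given an extension, $F=\hat A/A$ acts on the compact locally CAT(0) space $Y_*/A$ and induces the given outer action. Conversely, lifting a realisation to the universal cover produces an extension. ∎

**Example 2.6.** Let $\Phi=F(a,b)$. Map $\Phi\times\langle z\rangle$ onto the quaternion group by $a\mapsto i$, $b\mapsto j$, $z\mapsto-1$. The kernel is $A\cong F_5\times\mathbb Z$, with centre $\langle z^2\rangle$. Conjugation embeds $\Phi$ in $\mathrm{Aut}(A)$ as the preimage of a subgroup $(\mathbb Z/2)^2\le\mathrm{Out}(A)$.

An extension inducing this inclusion would be a central extension of the free group $\Phi$ by $\langle z^2\rangle$, so it would split. There would then be a $\Phi$-invariant homomorphism $\chi:A\to\mathbb Z$ with $\chi(z^2)=1$. Since $a^2z\in A$, we would have $\chi([a^2,b])=0$. But $c=[a,b]z\in A$ satisfies $(aca^{-1})c=[a^2,b]z^2$, giving $2\chi(c)=1$. So this subgroup is not realisable.

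## 3. The separator series

Let $G$ be $\mathrm{Out}(A)$, $U(A)$ or $\Sigma\mathrm{Out}(A)$. From now on, "elementary" excludes twists in the second case, and means "partial conjugation" in the third. The elementary automorphisms generate a normal subgroup $G^0$ of finite index. The group $G$ is generated by $G^0$, graph symmetries and inversions.

Any component of $\Gamma-L$ that meets $\operatorname{lk}L$ is full. It follows that the pieces of all separators are exactly the components of the graphs $\Gamma-\operatorname{st}u$.

Call a piece *free* if it is a single vertex and $G\ne\Sigma\mathrm{Out}(A)$, and *rigid* otherwise. A free piece can be folded, so it is not dominant. Put $M(L)=L^\perp$ if $G=\mathrm{Out}(A)$, and $M(L)=\operatorname{lk}L$ otherwise. Write $c(g,C)$ for the automorphism that conjugates $C$ by $g$ and fixes the other generators, when this is defined.

For a piece $C$ of $L$ and $u\in M(L)-C$, the *moves on $C$* are:

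- $c(u,C)$, if $C$ is rigid;
- $x\mapsto ux$, $x\mapsto xu$ and $x\mapsto x^{-1}$, if $C=\{x\}$ is free.

We say these moves have *type* $L$. Let $\mathcal D(C)$ be the group they generate, and let $G_L\le G^0$ be generated by the classes of all moves of type $L$. Put
$$N_k=\langle G_L:|L|\le k\rangle,\qquad N_{-1}=1 .$$

### 3.1 Detecting a separator

**Lemma 3.1.** Let $L$ be a separator.

(a) Every elementary transvection preserves $A_L$, and preserves $A_{\bar C}$ for each rigid piece $C$ of $L$.

(b) The outer class of each elementary automorphism has a representative preserving $A_L$. Given a rigid piece $C$ of $L$, it can be chosen to preserve $A_{\bar C}$ too.

*Proof.* (a) Here $|C|\ge2$, so each $y\in\bar C$ has a neighbour in $C$. If $y\le w$, then $w$ is equal or adjacent to that neighbour, so $w\in\bar C$. If $y\in L$, the same argument applies to any two pieces $C_1,C_2$ of $L$, and gives $w\in\bar C_1\cap\bar C_2=L$.

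(b) Only a partial conjugation by $w\notin L$ needs an argument. Choose a piece $C'$ of $L$ not containing $w$, taking $C'=C$ if possible. Then $\bar C'-\operatorname{st}w$ lies in one component of $\Gamma-\operatorname{st}w$. After composing with conjugation by a power of $w$, our automorphism fixes $\bar C'\supseteq L$. If $C'\neq C$, then $w\in C$, so it also preserves $A_{\bar C}$. ∎

Let $H_L=N_A(A_L)/A_L\cong A_{\operatorname{lk}L}$, and put $B_C=A_{C\cap\operatorname{lk}L}$. Then
$$H_L=\Big(\mathop{\ast}_{C\text{ rigid}}B_C\Big)*F(\text{free pieces of }L).\tag{2}$$
Let $FR_L\le\mathrm{Out}(H_L)$ be the *Fouxe-Rabinovitch group* of (2). It consists of the classes that act on each $B_C$ as a conjugation in $H_L$. It is generated by conjugations of a factor by a generator outside it, together with transvections and inversions of the free generators (Fouxe-Rabinovitch; see [DW, Theorem D]).

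Let $\Xi_L$ be the set of $N_A(A_L)$-conjugates of the groups $A_{\bar C}$, for rigid pieces $C$ of $L$. Each $A_{\bar C}$ is self-normalising, so $\Xi_L=\bigsqcup_C H_L/B_C$ as an $H_L$-set.

Consider pairs $(\alpha,\beta)$, where $\alpha\in\mathrm{Aut}(H_L)$ and $\beta$ is an $\alpha$-equivariant permutation of $\Xi_L$ preserving each orbit. Let $O_L$ be the group of these pairs, modulo those induced by elements of $H_L$. Lemma 3.1 gives a homomorphism
$$\rho_L:G^0\to O_L .$$

Let $Q_L\le O_L$ be the preimage of $FR_L$, and let $m_L$ be the number of rigid pieces with $B_C=1$. Nontrivial free factors are self-normalising, so there is an exact sequence
$$1\to R_L\to Q_L\to FR_L\to1,\qquad R_L=H_L^{m_L}/Z(H_L).$$
Here the centre is embedded diagonally, and $R_L=1$ if $m_L=0$. For any RAAG $B$ and $m\ge1$, the group $B^m/Z(B)\cong B^{m-1}\times B/Z(B)$ is a RAAG. So $R_L$ is a RAAG.

The moves on pieces with $B_C=1$ map onto generators of $R_L$, and the remaining moves of type $L$ give the generators of $FR_L$. Hence $\rho_L(G_L)=Q_L$.

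**Lemma 3.2.** If $L'\not\subseteq L$, then $\rho_{L'}(G_L)=1$.

*Proof.* A free piece $x$ of $L$ does not lie in $\operatorname{lk}L'$. So moves on $x$ are killed by $\rho_{L'}$, by Lemma 3.1(a).

Now consider a move $c(u,C)$, and pick $y\in L'-L$. Let $S$ be one of the sets $C$ and $V-\bar C$, chosen not to contain $y$. Up to an inner automorphism, the move is the map $\theta$ that conjugates $S$ by $u^{\pm1}$ and fixes the other generators. It fixes $\operatorname{st}y\supseteq\operatorname{lk}L'$.

Let $C'$ be any piece of $L'$. If $u\in\bar C'$, then $\theta$ preserves $A_{\bar C'}$. Otherwise $C'$ misses $\operatorname{st}u\supseteq L$. The connected set $C'\cup\{y\}$ then misses $L\cup S$, so $\theta$ fixes $\bar C'$. Thus $\theta$ preserves every $A_{\bar C'}$, and also their intersection $A_{L'}$. Hence $\rho_{L'}(\theta)=1$. ∎

### 3.2 The series

**Lemma 3.3.** If $|L|=k$, then $G_LN_{k-1}$ is normal in $G^0$. Each $N_k$ is normal in $G$.

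*Proof.* Symmetries and inversions permute the groups $G_L$. So it suffices to prove the first assertion, assuming inductively that $N_{k-1}$ is normal.

Fix a piece $C$ of $L$. Call an automorphism $\theta$ *good* if it preserves $A_{M(L)}$ and $A_{V-C}$, and in addition preserves $A_{\bar C}$ (for $C$ rigid) or fixes $C$ (for $C$ free).

Good automorphisms normalise $\mathcal D(C)$. In the rigid case, $\theta\,c(g,C)\,\theta^{-1}=c(\theta(g),C)$ for $g\in A_{M(L)-C}$. In the free case, $\theta$ conjugates $x\mapsto gx^{\pm1}g'$ to $x\mapsto\theta(g)x^{\pm1}\theta(g')$.

It is therefore enough to write the class of each elementary automorphism, and of its inverse, as $\theta_1\theta_2$ with $\theta_1\in G_LN_{k-1}$ and $\theta_2$ good.

*Inversions* are good or lie in $\mathcal D(C)$.

*A transvection of $y$ by $w$* preserves $A_L$, hence $A_{L^\perp}$. If it is a fold, it also preserves $A_{\operatorname{lk}L}$. By Lemma 3.1(a) it is good unless either $C=\{y\}$, or $w\in C$ and $y\notin C$. In the first case it lies in $\mathcal D(C)$. In the second, $y\notin L$, so $\operatorname{lk}y\subseteq\bar C-C=L$, and it is a move of type $\operatorname{lk}y\subseteq L$.

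*Partial conjugations by $w\in L$* are good.

*Partial conjugations by $w\notin L$.* Choose $C'$ as in Lemma 3.1(b), and let $D_0$ be the component of $\Gamma-\operatorname{st}w$ containing $\bar C'-\operatorname{st}w$. The partial conjugations by $w$ commute and their product is inner. So we need only treat $c(w,D)$ with $D\ne D_0$.

This automorphism fixes $L$. It also preserves $A_{\operatorname{lk}L}$: either $w\in\operatorname{lk}L$, or $L$ meets $D_0$ and so $\operatorname{lk}L-\operatorname{st}w\subseteq D_0$. It is good if $w\notin C$, or if $w\in C$ and $D\subseteq C$. In the remaining case $D$ is a component of $\Gamma-L$, so $c(w,D)$ is a product of moves of type $\partial D\subseteq L$. ∎

Let $\mathcal A_L$ be the group generated by:

- $c(z,C)$, where $C$ is a rigid piece of $L$ and the vertex $z$ lies in $M(L)\cap L$ or in $Z(B_C)$;
- $x\mapsto xz$, where $x$ is a free piece of $L$ and $z\in M(L)\cap L$.

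These generators commute.

**Lemma 3.4.** If $|L|=k$, then $G_L\cap\ker\rho_L\subseteq\mathcal A_LN_{k-1}$.

*Proof.* Write $A_{M(L)}=Z\times A_{\operatorname{lk}L}$, where $Z=A_{M(L)\cap L}$. A product $\varphi$ of moves of type $L$ fixes $L$ and the non-full components of $\Gamma-L$. It preserves $A_{M(L)}$, and conjugates each rigid piece $C$ by some $g_C\in A_{M(L)}$.

Suppose $\varphi$ induces the same pair $(\alpha,\beta)$ as $h\in A_{\operatorname{lk}L}$. Then $h^{-1}g_C$ normalises $A_{\bar C}$ and centralises $B_C$, so it lies in $Z\times Z(B_C)$. Also $h^{-1}\varphi(x)h\in xZ$ for each free piece $x$.

So, modulo inner automorphisms and $\mathcal A_L$, the map $\varphi$ only conjugates the non-full components, by an element of $A_{M(L)}$. Each such component $D$ is a piece of the separator $\partial D\subsetneq L$, and $M(L)\subseteq M(\partial D)-D$. This conjugation therefore lies in $N_{k-1}$. ∎

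**Theorem 3.5.** There are subgroups $N_{k-1}\le N_k'\le N_k''\le N_k$, all normal in $G$, with
$$N_k/N_k''\cong\prod_{|L|=k}FR_L,\qquad N_k''/N_k'\cong\prod_{|L|=k}R_L .$$
The group $N_k'/N_{k-1}$ is polycyclic, and lies in the image of $\langle\mathcal A_L:|L|=k\rangle$.

Put $N=N_{|V|}$. If $G$ is $U(A)$ or $\Sigma\mathrm{Out}(A)$, then $G/N$ is finite. If $G=\mathrm{Out}(A)$, there is a normal subgroup $N^+$ of $G$, with $N\le N^+\le G^0$, such that $N^+/N$ is virtually polycyclic and
$$G^0/N^+\cong\prod_{[u]:\ |[u]|\ge2}\mathrm{GL}(|[u]|,\mathbb Z).$$

*Proof.* By Lemma 3.3, $N_k/N_{k-1}$ is the product of the normal subgroups $G_LN_{k-1}/N_{k-1}$ with $|L|=k$. By Lemma 3.2, $\rho_L$ kills $N_{k-1}$ and all of these subgroups except its own. So $(\rho_L)_{|L|=k}$ maps $N_k$ onto $\prod Q_L$. Let $N_k'$ be the kernel, and $N_k''$ the preimage of $\prod R_L$. Both are normal in $G$, since symmetries and inversions permute the constructions.

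The group $N'_k/N_{k-1}$ is the product of the images of the groups $G_L\cap\ker\rho_L$. These images are normal, and are finitely generated abelian by Lemma 3.4. So their product is polycyclic.

The group $N$ contains all partial conjugations and all folds in $G$. This settles the top quotient for $U(A)$ and $\Sigma\mathrm{Out}(A)$.

For $\mathrm{Out}(A)$, the group $G^0/N$ is a quotient of the group $T$ generated by twists and inversions. The group $T$ embeds in $\mathrm{GL}(H_1(A))$ as a block triangular group, with a full diagonal block for each class $[u]$. When $|[u]|\ge2$, (D) shows that all of $G^0$ acts on the subquotient $\mathbb Z^{{\uparrow}u}/\mathbb Z^{{\uparrow}u-[u]}$ of $H_1(A)$. Moves act trivially there. Let $N^+$ be the kernel of these actions. Then $N^+/N$ is a quotient of a virtually unipotent subgroup of $T$, so it is virtually polycyclic. ∎

We call the successive quotients of this series its *layers*.

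## 4. Proof of Theorem B

Let $\mathcal E$ be the class of groups with a cocompact model for $\underline E$. We use Lück's transitivity principle (see [LW, §5]):

**(T)** Suppose $\Lambda$ acts cocompactly on a $\Lambda$-CW complex in which finite subgroups have contractible fixed sets and all cell stabilisers lie in $\mathcal E$. Then $\Lambda\in\mathcal E$.

The model is obtained by replacing each equivariant cell $\Lambda/H\times D^n$ by $(\Lambda\times_H\underline EH)\times D^n$. In particular, a group lies in $\mathcal E$ if it has a quotient in $\mathcal E$ whose finite subgroups all have preimages in $\mathcal E$.

We descend the series of Theorem 3.5. It suffices to prove the following for consecutive terms $J\le J'$: *every subgroup $\Lambda\le G/J$ containing $J'/J$ with finite index lies in $\mathcal E$.*

**Virtually polycyclic layers.** Here $\Lambda$ is virtually polycyclic, and such groups lie in $\mathcal E$ [Lü].

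**RAAG layers.** By Theorem A, $\Lambda$ acts properly and cocompactly on a proper CAT(0) space. Such groups lie in $\mathcal E$ [On, Proposition A].

**The arithmetic layer.** The well-rounded retract of a lattice $\mathbb Z^n$ is a cocompact model for $\underline E\,\mathrm{GL}(n,\mathbb Z)$ [As]. The group $\Lambda$ permutes the lattices in Theorem 3.5, so it acts properly and cocompactly on the product of their retracts. The fixed set of a finite subgroup is a product, over its orbits of factors, of fixed sets in single factors. It is therefore contractible.

**Fouxe-Rabinovitch layers.** Let $\mathcal K_L$ be the spine of the relative Outer space of (2) [GL1]. It is the realisation of the poset of minimal $H_L$-trees with trivial edge stabilisers whose nontrivial vertex stabilisers are the conjugates of the nontrivial $B_C$. If $H_L$ is a single $B_C$ or is cyclic, then $FR_L$ is finite and we take $\mathcal K_L$ to be a point. We use three known facts.

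1. The group $FR_L$ acts cocompactly on $\mathcal K_L$ [GL1, DW].
2. A finite subgroup of $\mathrm{Out}(H_L)$ permuting the conjugacy classes of the $B_C$ has contractible fixed set in $\mathcal K_L$. In the relative Outer space the fixed set is nonempty by [HK2], and then contractible by [GL2, Theorem 8.3]. The spine is an equivariant deformation retract.
3. The elements of $FR_L$ that fix a tree and act trivially on its quotient graph form its *group of twists*. This group is $\prod_C B_C^{v_C}/Z(B_C)$, where the $v_C$ are the valences in the quotient graph [DSW, §3.2]. In particular, it is a RAAG.

Elements of $G$ permute the conjugacy classes of the groups $A_L$ with $|L|=k$. They induce isomorphisms between the groups $H_L$, well defined up to inner automorphisms, which respect the conjugacy classes of the $B_C$. So $G/N_k''$ acts on $\prod_{|L|=k}\mathcal K_L$, which we triangulate using the product poset.

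The group $\Lambda$ contains $\prod FR_L$, so it acts cocompactly by fact 1. Its finite subgroups have contractible fixed sets by fact 2 and the argument for the arithmetic layer. The stabiliser of a simplex contains, as a normal subgroup of finite index, the product of the twist groups of the trees at its top vertex. By fact 3 and Theorem A, this stabiliser lies in $\mathcal E$. Now (T) gives $\Lambda\in\mathcal E$.

This proves $G\in\mathcal E$. Finally, the kernel of $\mathrm{Aut}(A)\to\mathrm{Out}(A)$ is the RAAG $A/Z(A)$, so Theorem A and (T) give $\mathrm{Aut}(A)\in\mathcal E$. ∎

## 5. Proof of Theorem C

We construct a polycyclic subgroup $\Pi\le G$ that has full dimension in every layer.

### 5.1 Choices

Fix a total order $\prec$ on $V$ such that $v\prec w$ whenever $v\le w$ and $w\not\le v$.

If $G=\Sigma\mathrm{Out}(A)$, call every vertex *top*. Otherwise, call $u$ top if there is no $w\succ u$ with $\operatorname{lk}u\subseteq\operatorname{lk}w$; there is then one top vertex for each maximal link. Dominant vertices are top. If $u,w$ are distinct non-adjacent top vertices, the component of $\Gamma-\operatorname{st}u$ containing $w$ is rigid.

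For each rigid piece $C$ of $L$ that meets $\operatorname{lk}L$, choose a clique $K(C)\subseteq C\cap\operatorname{lk}L$ of largest size consisting of top vertices. Its size is $\omega(C\cap\operatorname{lk}L)$. Indeed, when $|C|\ge2$, replacing a vertex $v$ of a clique in $C\cap\operatorname{lk}L$ by a top vertex $w$ with $\operatorname{lk}v\subseteq\operatorname{lk}w$ gives another such clique of the same size.

Next choose a *main piece* of each separator $L$.

- If some rigid piece meets $\operatorname{lk}L$, choose one with $|K(C)|=\omega(\operatorname{lk}L)$. In this case no free piece of $L$ is top.
- Otherwise $\operatorname{lk}L$ consists of free pieces, and exactly one of them, $x$, is top. Choose $C=\{x\}$ and put $K(C)=\{x\}$.

### 5.2 The subgroup $\Pi$

Let $u$ be top. The *ends at $u$* are the following subsets of $V^{\pm}=V\cup V^{-1}$:

- $D\cup D^{-1}$, for each rigid component $D$ of $\Gamma-\operatorname{st}u$;
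- $\{x\}$ and $\{x^{-1}\}$, for each free component $D=\{x\}$.

The *type* of such an end is $\partial D$. A *$u$-function* is a map $f:V^\pm\to\mathbb Z$ that is constant on each end and zero elsewhere. It defines an automorphism
$$\varphi_{u,f}(v)=u^{f(v)}\,v\,u^{-f(v^{-1})}.$$
This is a product of powers of moves, one for each end and of the same type as that end. Adding the same constant on all ends changes it by an inner automorphism.

Let $L$ be a separator with $u\in\operatorname{lk}L$, and let $C$ be its piece containing $u$. The ends of type $L$ at $u$ come from the other pieces of $L$. Say that $f$ is *admissible at $L$* if it satisfies the applicable condition below.

1. If $u\in K(C)$ and $C$ is main, there is no condition.
2. If $u\in K(C)$ and $C$ is not main, $f$ takes a single value on all ends of type $L$.
3. If $u\notin K(C)$, $f$ takes a single value on all ends of type $L$ and on $K(C)-\operatorname{st}u$.

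In case 3, $K(C)-\operatorname{st}u$ is a nonempty clique of top vertices. It lies in one rigid component $D\subsetneq C$ of $\Gamma-\operatorname{st}u$, and $\partial D\supsetneq L$. Hence:

**(‡)** The condition at $L$ involves only ends whose type contains $L$. It can be met by changing the values on the ends of type $L$.

Call $f$ *admissible* if it is admissible at every such $L$. The conditions are equalities between values. So the admissible functions form a free abelian group with a basis of $\{0,1\}$-valued functions.

By (‡), the contribution of $L$ to the rank is the number of ends of type $L$ in case 1, one in case 2, and zero in case 3. Let $e_L$ be the number of rigid pieces of $L$ plus twice the number of free pieces. Summed over all top $u$, the contribution of $L$ is
$$p_L=(e_L-2)\,\omega(\operatorname{lk}L)+\sum_{C\text{ rigid}}\omega(C\cap\operatorname{lk}L).$$
To see this, note that each vertex of the main clique contributes $e_L-1$ if the main piece is rigid, and $e_L-2$ if it is free.

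Let $\Pi_u\le G$ be the abelian group generated by the admissible $\varphi_{u,f}$ and, if $G=\mathrm{Out}(A)$, the twists $t_{v,u}:v\mapsto vu$ with $v\sqsubseteq u$ and $v\prec u$. Let $\Pi$ be generated by all the $\Pi_u$.

**Lemma 5.1.** Admissible automorphisms $\varphi_{u,f}$ and $\varphi_{w,g}$ commute in $\mathrm{Out}(A)$.

*Proof.* This is clear if $u$ and $w$ commute. Otherwise, add constants so that $f(w^{\pm1})=g(u^{\pm1})=0$. It then suffices to show that $f(a)g(a)=0$ for all $a\in V^\pm$.

Suppose $f(a)\ne0$, and let $D$ be the component of $\Gamma-\operatorname{st}u$ containing the vertex underlying $a$. Then $w\notin D$, so $D$ misses $\operatorname{st}w$. If also $g(a)\neq0$, then by symmetry $D$ is also a component of $\Gamma-\operatorname{st}w$. Choose such an $a$ with $L=\partial D$ as large as possible. Both $u$ and $w$ lie in $\operatorname{lk}L$.

Suppose they lie in different pieces of $L$. We may assume that the piece containing $u$ is not main. Then $f$ is constant on the ends of type $L$, so $f(a)=f(w)=0$, a contradiction.

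Suppose they lie in the same piece $C$. We may assume $u\notin K(C)$. Pick $y\in K(C)-\operatorname{st}u$. Then $f(y)=f(a)\ne0$, so $y\notin\operatorname{st}w$ by the second paragraph. Hence $w\notin K(C)$, and $g(y)=g(a)\neq0$. But the end containing $y$ has type strictly larger than $L$, a contradiction. ∎

**Lemma 5.2.** If $u\prec w$ are top, then $\Pi_u$ normalises $\Pi_w$.

*Proof.* It remains to treat twists. The twists $t_{v,u}$ and $t_{v',w}$ commute unless $v'=u$, and in that case their commutator is $t_{v,w}^{\pm1}$.

A twist $t_{v,z}$ commutes with $\varphi_{y,f}$ whenever $y\neq v$. Indeed, either $z$ commutes with $y$, or $v$ and $z$ lie in the same rigid component of $\Gamma-\operatorname{st}y$.

The only remaining pair is $t=t_{u,w}$ and $\varphi=\varphi_{u,f}$, where $u\sqsubseteq w$. We have $t\varphi t^{-1}=\varphi\varphi'$, with
$$\varphi'(v)=w^{f(v)}\,v\,w^{-f(v^{-1})}.$$
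We must show that $\varphi'\in\Pi_w$.

On $\operatorname{st}w$, the map $\varphi'$ only twists vertices $x$ that are free components of $\Gamma-\operatorname{st}u$. These satisfy $x\sqsubseteq w$. They are not dominant, so $x\prec w$.

Outside $\operatorname{st}w$, the map is $\varphi_{w,f'}$, where $f'$ is the restriction of $f$. We check that $f'$ is admissible at a separator $L$ with $w\in\operatorname{lk}L$. Let $C$ be the piece containing $w$. Every vertex of $L$ has a neighbour outside $\operatorname{st}w$, so $u\notin L$.

Suppose there is $y\in L-\operatorname{st}u$. By (‡), every end involved in the condition is adjacent to $y$. So all of them lie in the rigid component of $\Gamma-\operatorname{st}u$ containing $y$, on which $f$ is constant.

Otherwise $u\in C\cap\operatorname{lk}L$, and $u$ and $w$ have the same ends of type $L$. If $u\in K(C)$, then $w\in K(C)$ by maximality, and the two conditions agree. If $u\notin K(C)$, then condition 3 for $f$ implies the condition for $f'$, because $K(C)-\operatorname{st}w\subseteq K(C)-\operatorname{st}u$. ∎

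**Lemma 5.3.** The group $\Pi$ is poly-$\mathbb Z$, and is free abelian if $G$ is $U(A)$ or $\Sigma\mathrm{Out}(A)$. Its Hirsch length $h(\Pi)$ is the number given for $G$ in Theorem C.

*Proof.* For $w\ne u$, the generators of $\Pi_w$ preserve $A_{V-u}$. Suppose that $\varphi_{u,f}\prod_v t_{v,u}^{k_v}$ sends each element of $A_{V-u}$ into a conjugate of $A_{V-u}$.

Exponent sums in $u$ show that all $k_v=0$ and that $f(v)=f(v^{-1})$ for all $v$. Suppose $f(v)\ne f(v')$ for some $v,v'\notin\operatorname{st}u$. Then the image of $vv'$ is conjugate to $vu^jv'u^{-j}$ with $j\ne0$. Retracting to the free group $\langle u,v,v'\rangle$ shows that this is not conjugate into $A_{V-u}$. So $f$ takes a single value on all ends, and the automorphism is inner.

Therefore $\Pi_u\cap\langle\Pi_w:w\ne u\rangle=1$. Moreover, $\Pi_u$ is free abelian. Its rank is the rank of the group of admissible functions, plus the number of its twists, minus one if $u$ is non-central.

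By Lemma 5.2, $\Pi$ is an iterated semidirect product of the $\Pi_u$. Without twists the product is direct, by Lemma 5.1. For $G=\mathrm{Out}(A)$, each edge with nested stars contributes exactly one twist. So
$$h(\Pi)=\sum_Lp_L-\#\{\text{non-central top vertices}\},$$
with $\tau$ added when $G=\mathrm{Out}(A)$. ∎

### 5.3 The upper bound

The group $G$ is virtually torsion-free [CV], and so are all its layers. Hence $\operatorname{vcd}G$ is at most the sum of the vcds of the layers. Hirsch length is additive, and $h(\Pi)\le\operatorname{vcd}G$. So it suffices to show that, for each layer $J'/J$, the image of $\Pi\cap J'$ has Hirsch length at least $\operatorname{vcd}(J'/J)$.

**Layers above $N$.** Only $G=\mathrm{Out}(A)$ matters. The twists in $\Pi$ generate the unitriangular subgroup of $T$. They therefore give a finite-index subgroup of $N^+/N$, and the unitriangular subgroup of each $\mathrm{GL}(n,\mathbb Z)$. The latter has Hirsch length $\binom n2=\operatorname{vcd}\mathrm{GL}(n,\mathbb Z)$, by Borel–Serre.

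For the remaining layers, fix a separator $L$ with $|L|=k$. Applying (‡) in order of decreasing type gives:

**(∗)** If a $u$-function $f$ is admissible at all separators of size at least $k$, then $\varphi_{u,f}\in\Pi N_{k-1}$.

**The layers $\prod FR_L$ and $\prod R_L$.** By (‡), statement (∗) applies to any $f$ that is supported on ends of type $L$ and is admissible at $L$. So $\Pi N_{k-1}$ contains:

- all moves of type $L$ that multiply or conjugate by a vertex of the main clique;
- $c(u,C)$, for each rigid piece $C$ of $L$ and each $u\in K(C)$.

For the second item, take $f=-1$ on all ends of type $L$. Then $\varphi_{u,f}$ and $c(u,C)$ agree modulo inner automorphisms and $N_{k-1}$.

These elements have trivial image in $Q_{L'}$ for the other separators $L'$ of size $k$. The moves on pieces with $B_C=1$ generate an abelian subgroup of $R_L$ of rank $\operatorname{cd}R_L$, because the main clique is a largest clique of $\operatorname{lk}L$.

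If $FR_L$ is infinite, the images of all these elements in $FR_L$ generate a free abelian group of rank $\operatorname{vcd}FR_L$. When some $B_C\ne1$, it is exactly the subgroup realising the vcd in [DSW, Theorem A and the final remark of §3]. Otherwise it is the standard subgroup $\mathbb Z^{2r-3}\le\mathrm{Out}(F_r)$ of [CuV].

**The layer $N_k'/N_{k-1}$.** We show that $\mathcal A_L\subseteq\Pi N_{k-1}$, so that $\Pi\cap N_k'$ maps onto this layer.

A vertex $z\in Z(B_C)$ lies in $K(C)$, so $c(z,C)$ was treated above. Now let $z\in L\cap L^\perp$, with $G=\mathrm{Out}(A)$. If $z\le w$, then $w\in L\subseteq\operatorname{st}z$ by Lemma 3.1(a), so $z$ is top. For a free piece $x$ of $L$ we have $x\sqsubseteq z$ and $x\prec z$, so the twist $x\mapsto xz$ lies in $\Pi$.

Finally, $c(z,C)=\varphi_{z,f}$, where $f$ is the indicator function of $(C-\operatorname{st}z)^{\pm}$. Let $L'$ be a separator with $z\in\operatorname{lk}L'$ and $|L'|\ge k$. Since $z\in L-L'$, there is some $y\in L'-L$. The ends involved in the condition at $L'$ miss $L$ and are adjacent to $y$. So they lie in a single component of $\Gamma-L$, and $f$ is constant on them. Thus (∗) applies.

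This proves $\operatorname{vcd}G=h(\Pi)$, and Lemma 5.3 gives the formulas.

For $G=U(A)$, the group $\Pi$ is free abelian and is generated by automorphisms $\varphi_{u,f}$ with $f$ taking values in $\{0,1\}$. Those that are not inner are $\Gamma$-Whitehead automorphisms. By [MV, Theorems 4.25 and 4.28],
$$\operatorname{rank}\Pi\le\text{principal rank}\le\operatorname{vcd}U(A).$$
The outer terms are equal, which completes the proof. ∎

## References

- [Ab] A. Abgrall, *Relative untwisted Outer space for right-angled Artin groups*, arXiv:2503.09588.
- [AM] Y. Antolín, A. Minasyan, *Tits alternatives for graph products*, J. Reine Angew. Math. 704 (2015).
- [As] A. Ash, *Small-dimensional classifying spaces for arithmetic subgroups of general linear groups*, Duke Math. J. 51 (1984).
- [BCV1] C. Bregman, R. Charney, K. Vogtmann, *Outer space for RAAGs*, Duke Math. J. 172 (2023).
- [BCV2] C. Bregman, R. Charney, K. Vogtmann, *Finite groups of untwisted outer automorphisms of RAAGs*, arXiv:2308.09222.
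- [BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
- [Co] G. Corrigan, *Outer space and finiteness properties for symmetric automorphisms of RAAGs, and generalisations*, arXiv:2503.05527.
- [CS] P.-E. Caprace, M. Sageev, *Rank rigidity for CAT(0) cube complexes*, Geom. Funct. Anal. 21 (2011).
- [CSV] R. Charney, N. Stambaugh, K. Vogtmann, *Outer space for untwisted automorphisms of right-angled Artin groups*, Geom. Topol. 21 (2017).
- [CuV] M. Culler, K. Vogtmann, *Moduli of graphs and automorphisms of free groups*, Invent. Math. 84 (1986).
- [CV] R. Charney, K. Vogtmann, *Finiteness properties of automorphism groups of right-angled Artin groups*, Bull. Lond. Math. Soc. 41 (2009).
- [DSW] M. Day, A. Sale, R. Wade, *Calculating the virtual cohomological dimension of the automorphism group of a RAAG*, arXiv:1909.03086.
- [DW] M. Day, R. Wade, *Relative automorphism groups of right-angled Artin groups*, J. Topol. 12 (2019).
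- [Fi] E. Fioravanti, *Coarse-median preserving automorphisms*, arXiv:2101.04415.
- [GL1] V. Guirardel, G. Levitt, *The outer space of a free product*, Proc. Lond. Math. Soc. 94 (2007).
- [GL2] V. Guirardel, G. Levitt, *Deformation spaces of trees*, Groups Geom. Dyn. 1 (2007).
- [HK1] S. Hensel, D. Kielak, *Nielsen realisation for untwisted automorphisms of right-angled Artin groups*, arXiv:1410.1618.
- [HK2] S. Hensel, D. Kielak, *Nielsen realisation by gluing: limit groups and free products*, arXiv:1601.02187.
- [HW] G. C. Hruska, D. Wise, *Finiteness properties of cubulated groups*, Compos. Math. 150 (2014).
- [La] M. Laurence, *A generating set for the automorphism group of a graph group*, J. Lond. Math. Soc. 52 (1995).
- [Lü] W. Lück, *Survey on classifying spaces for families of subgroups*, arXiv:math/0312378.
- [LW] W. Lück, M. Weiermann, *On the classifying space of the family of virtually cyclic subgroups*, Pure Appl. Math. Q. 8 (2012).
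- [MV] B. Millard, K. Vogtmann, *Cube complexes and abelian subgroups of automorphism groups of RAAGs*, arXiv:1902.00871.
- [On] P. Ontaneda, *Cocompact CAT(0) spaces are almost geodesically complete*, Topology 44 (2005).
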